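\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cx}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\bfm}{\mathbf m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\mathrm{vol}}

\title[Non-orientable surface groups]{Components of Representation Spaces of Non-orientable Surface Groups}
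\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be the fundamental group of a closed non-orientable surface of negative Euler characteristic, and let $G$ be a connected real semisimple Lie group with finite center. We show that every component of $\Hom(\Gamma,G)$ either contains a representation into a compact subgroup or consists of discrete faithful representations that are positive in some simple factor. There is exactly one component of the first kind for each class in $\pi_1G/2\pi_1G$. We deduce the number of components for all Hermitian groups, for $PSL(n,\R)$, and for many other groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be the connected sum of $\ell\ge3$ projective planes. Its fundamental group is
\begin{equation}\label{pres}
\Gamma=\big\langle\, a,b,c_1,\dots,c_{\ell-2}\ \big|\ [a,b]\,c_1^2\cdots c_{\ell-2}^2\,\big\rangle .
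\end{equation}
For a representation of $\Gamma$ in a connected Lie group $G$, lift the generators to the universal cover of $G$ and evaluate the relator. This defines a locally constant map
\begin{equation}\label{obs}
o:\Hom(\Gamma,G)\longrightarrow \pi_1G/2\pi_1G .
\end{equation}
The component problem asks how far $o$ is from classifying the connected components. We answer this for every connected real semisimple group with finite center.

The answer is Theorem~\ref{main}. \emph{Each fiber of $o$ has exactly one component that contains a representation into a compact subgroup. Every other component is positive, and in particular consists of discrete faithful representations.} Positive components can occur only if the Lie algebra of $G$ has a simple ideal in the following list:
\begin{equation}\label{list}
\begin{gathered}
\text{split real forms other than }\mathfrak{sp}(2n,\R),\ n\ge1;\\
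\mathfrak{so}(p,q),\ 3\le p\le q;\qquad
\mathfrak e_{6(2)},\quad \mathfrak e_{7(-5)},\quad \mathfrak e_{8(-24)}.
\end{gathered}
\end{equation}
For all other groups, $o$ is a complete invariant.

For orientable surfaces the problem goes back to Goldman \cite{go} and Hitchin \cite{h1,h2}. Bradlow, Collier, Garc\'ia-Prada, Gothen and Oliveira \cite{bcggo} constructed the Cayley components, and conjectured that these and the maximal components are the only ones not labeled by topological invariants. Our theorem is the non-orientable counterpart of that statement. For non-orientable surfaces, Ho and Liu \cite{hl1,hl2} treated compact groups, Palesi \cite{p1,p2} treated $PSL(2,\R)$ and $PGL(2,\R)$, and Dur\'an Batalla \cite{db} treated the isometry group of hyperbolic $3$-space. Alessandrini, Lee and Schaffhauser \cite{als} described the Hitchin components, and Schaffhauser and Scognamiglio \cite{ss} counted components of real loci in moduli spaces of Higgs vector bundles. We know of no earlier count for a noncompact real form of higher rank, such as $SL(3,\R)$ or $Sp(4,\R)$.

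The problem cannot be settled by counting components on the orientation cover, because the fixed set of an involution of a connected space may be disconnected. For instance, Palesi's two components for $PSL(2,\R)$ both restrict to the component of Euler class zero. Like Hitchin, we minimize the energy of harmonic maps over a component. The difficulty is that the minimum may be a singular point, where the admissible directions are cut out by real quadratic equations. We show that, at a well chosen minimum, some Lagrange multiplier nevertheless makes the Hessian nonnegative in \emph{all} directions. This turns minimality into a pointwise algebraic condition, which can be solved uniformly in $G$.

Section~\ref{sec2} produces the minimum and its multipliers, and Section~\ref{sec3} derives the algebraic condition. Section~\ref{sec4} is pure Lie theory and solves that condition. Section~\ref{sec5} proves the main theorem. Section~\ref{sec6} counts components in examples; in particular, $\Hom(\Gamma,PSL(n,\R))$ has $3$, $2$ or $6$ components according as $n$ is odd, $n\equiv2$ or $n\equiv0$ modulo $4$.

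\section{Flat Connections of Least Energy}\label{sec2}

Fix a hyperbolic metric on $N$. Let $X\to N$ be the orientation cover, $\sigma$ its deck involution, and $\Gamma^+=\pi_1X$. Then $X$ is a Riemann surface of genus $\ell-1\ge2$, with canonical bundle $K$. We regard objects on $N$ as $\sigma$-invariant objects on $X$, and take all integrals over $X$. Note that $\sigma$ anticommutes with the Hodge star.

Let $G$ be connected and semisimple with finite center. Choose a maximal compact subgroup $H$; it is connected. Write $\fg=\fh\oplus\fm$ for the Cartan decomposition, $\theta$ for the Cartan involution, $B$ for the Killing form, and $\langle u,v\rangle=-B(u,\theta v)$.

A representation $\rho$ and a $\rho$-equivariant map $\widetilde N\to G/H$ determine a bundle of Lie algebras $\bg=\bh\oplus\bfm$ with a flat connection
\[
D=\nabla+\psi ,
\]
where $\nabla$ is an $H$-connection and $\psi\in\Omega^1(\bfm)$. Up to a constant, the energy of the map is $\|\psi\|^2$, and the map is harmonic when $\nabla^*\psi=0$. The connection $\widehat D=\theta D\theta=\nabla-\psi$ is also flat, and
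\[
D^*=-*\widehat D*,\qquad \widehat D^*=-*D* .
\]
In the harmonic case $D^*\psi=0$, and on sections the cross terms cancel to give
\begin{equation}\label{weitz}
D^*D=\widehat D^*\widehat D=\nabla^*\nabla+(\ad\psi)^*\ad\psi .
\end{equation}
Thus $D$ and $\widehat D$ have the same parallel sections over $X$, namely
\[
\fz=\{\xi\in\Omega^0(X,\bg)\ |\ \nabla\xi=0,\ [\psi,\xi]=0\}.
\]
This Lie algebra is preserved by $\theta$ and $\sigma$. Let $\fz^-$ be the $(-1)$-eigenspace of $\sigma$, and let $\ft^-$ be the $\bh$-valued part of $\fz^-$.

Fix a connected component $\cC$ of $\Hom(\Gamma,G)$. It is closed, and it is invariant under conjugation because $G$ is connected.

\begin{lemma}\label{min}
Among all pairs consisting of some $\rho\in\cC$ and a $\rho$-equivariant map, there is one of least energy. It is harmonic, and it can be chosen so that $\fz$ is abelian.
\end{lemma}

\begin{proof}
Take a minimizing sequence and run the equivariant harmonic map heat flow for unit time. This does not increase the energy, and the Eells--Sampson estimate makes the maps uniformly Lipschitz (see \cite{co,do}). After conjugation they all send a fixed base point to $eH$. The images of the generators are then bounded in $G$, so a subsequence of the pairs converges. By lower semicontinuity the limit has least energy. It is therefore harmonic and smooth.

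Among the minimizers choose one with $\dim\fz$ least. Let $\xi\in\fz$ be $\bh$-valued with $\sigma\xi=\pm\xi$. Choose a nonzero real harmonic $1$-form $\omega$ on $X$ with $\sigma^*\omega=\pm\omega$, with the same sign. The connections $D_t=D+t\,\omega\otimes\xi$ are flat and $\sigma$-invariant, and they have the same $\psi$ as $D$. Hence they too are minimizers.

On the $i\lambda$-eigenbundle of $\ad\xi$, the holonomy of $D_t$ is that of $D$ times the character $\exp(-it\lambda\int\omega)$. For $\lambda\ne0$ and small $t$ these characters are distinct, and only finitely many characters can occur as subrepresentations of a given representation. So for some $t$ all $D_t$-parallel sections lie in $\ker\ad\xi$, where $D_t=D$. By the minimality of $\dim\fz$, the element $\xi$ is central in $\fz$.

Thus the $\bh$-valued part of $\fz$ is central. If $\xi_1,\xi_2\in\fz$ are $\bfm$-valued, then $\xi=[\xi_1,\xi_2]$ is $\bh$-valued, and $B(\xi,\xi)=B([\xi,\xi_1],\xi_2)=0$. Hence $\xi=0$.
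\end{proof}

We keep this minimizer for the rest of Sections~\ref{sec2} and~\ref{sec3}. Put
\[
\cH=\{v\in\Omega^1(X,\bg)\ |\ Dv=0,\ D^*v=0\},\qquad
\mu_\xi(a)=\int B(\xi,[a\wedge a]).
\]
The next lemma is the form of the quadraticity theorem of Goldman and Millson \cite{gm} that we need. On a surface it has a short proof.

\begin{lemma}\label{kur}
Suppose that $v\in\cH$ is $\sigma$-invariant and that $\mu_\xi(v)=0$ for all $\xi\in\fz^-$. Then there is a smooth path of $\sigma$-invariant forms $a_t=tv+O(t^2)$, defined for small $|t|$, such that $D+a_t$ is flat.
\end{lemma}

\begin{proof}
If $\sigma\xi=\xi$, then $\mu_\xi(v)=0$ because $\sigma$ reverses orientation. So $\mu_\xi(v)=0$ for all $\xi\in\fz$. Let $\mathcal G$ be the Green operator on $2$-forms. The implicit function theorem gives a unique small solution $a=a_t$ of
\[
a=tv-\tfrac12D^*\mathcal G[a\wedge a].
\]
It is smooth and $\sigma$-invariant. The curvature $Da+\frac12[a\wedge a]$ is the harmonic part of $\frac12[a\wedge a]$. The harmonic $2$-forms are the forms $\xi\,\vol$ with $\xi\in\fz$, so it suffices to show that every $\mu_\xi(a)$ vanishes.

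The form $*v$ is $\widehat D$-closed, the form $*a-t*v$ is $\widehat D$-exact, and $\widehat D\xi=0$. Since $[a\wedge a]=[*a\wedge*a]$, Stokes' theorem gives
\[
\mu_\xi(a)=\mu_\xi(*a)=t^2\mu_\xi(*v)=t^2\mu_\xi(v)=0. \qedhere
\]
\end{proof}

The holonomy of $D+a_t$ stays in $\cC$. With the reduction to $H$ held fixed, its energy is $\|\psi+a_t^{\fm}\|^2$, where $a^\fm$ denotes the $\bfm$-part of $a$.

\begin{defn}
A \emph{multiplier} is a section $\zeta\in\Omega^0(X,\bh)$ with
\begin{equation}\label{mult}
\sigma\zeta=-\zeta,\qquad \nabla\zeta=0,\qquad [\zeta,\psi]=*\psi .
\end{equation}
\end{defn}

Adding an element of $\ft^-$ to a multiplier gives another multiplier.

\begin{lemma}\label{multlemma}
Multipliers exist. Each multiplier $\zeta$ commutes with $\fz$ and is pointwise orthogonal to the center of $\fh$. If $D+a$ is flat, then
\begin{equation}\label{Q}
\|\psi+a^\fm\|^2-\|\psi\|^2=Q_\zeta(a):=\|a^\fm\|^2+\mu_\zeta(a).
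\end{equation}
\end{lemma}

\begin{proof}
Let $v$ be the projection of $\psi$ to $\cH$; it is $\sigma$-invariant. For $\xi\in\fz$, the operator $\ad\xi$ commutes with $D$ and $D^*$ and kills $\psi$. Hence $[\xi,v]=0$ and $\mu_\xi(v)=0$. Along the path of Lemma~\ref{kur} the energy has derivative $2\|v\|^2$, so $v=0$.

Since also $D^*\psi=0$, we have $\psi=D^*(\zeta\,\vol)$ for a section $\zeta$ of $\bg$. Equivalently, $*\psi=\widehat D\zeta$. Then $\widehat D^*\widehat D\zeta=*[\psi\wedge\psi]$ is $\bh$-valued. By \eqref{weitz} the $\bfm$-part of $\zeta$ lies in $\fz$, and we discard it. The two components of $*\psi=\widehat D\zeta$ are now the last two equations in \eqref{mult}. Replacing $\zeta$ by $\frac12(\zeta-\sigma\zeta)$ gives the first.

Let $\zeta$ be any multiplier and let $\xi\in\fz$. By \eqref{mult}, $[\zeta,\xi]\in\fz$. This element is $B$-orthogonal to $\fz$ because $\fz$ is abelian. As $\fz$ is $\theta$-stable, it vanishes.

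Because $H$ is connected, a central element of $\fh$ defines a $\sigma$-invariant $\nabla$-parallel section. Its inner product with $\zeta$ is a constant function that changes sign under $\sigma$, so it is zero.

Finally, if $Da=-\frac12[a\wedge a]$, then $2\langle\psi,a\rangle=2\langle\zeta\,\vol,Da\rangle=\mu_\zeta(a)$ for the $L^2$ inner product. This is \eqref{Q}.
\end{proof}

\section{The Second Variation at Singular Points}\label{sec3}

A multiplier $\zeta$ splits the complexified bundles into the eigenbundles $\bh_k$ and $\bfm_k$ of $\ad(i\zeta)$, with $k\in\R$. They are holomorphic for $\bar\partial=\nabla^{0,1}$. Write $\psi=\varphi+\bar\varphi$ with $\varphi$ of type $(1,0)$. The Higgs field $\varphi$ is holomorphic, and by \eqref{mult} it is a section of $\bfm_1\otimes K$. We obtain two-term complexes
\begin{equation}\label{Ck}
C_k:\qquad \bh_k\xrightarrow{\ \ad\varphi\ }\bfm_{k+1}\otimes K .
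\end{equation}

We first recall Hitchin's diagonalization of the Hessian \cite{h2}. Identify a real form $v=\alpha+b\in\Omega^1(\bh)\oplus\Omega^1(\bfm)$ with the pair $(\beta,\chi)=(\alpha^{0,1},b^{1,0})$. Multiplication of the pair by $i$ is the operator $I=*\,\theta$. The space $\cH$ is defined by $Dv=D(Iv)=0$, that is,
\[
\bar\partial\chi+[\varphi\wedge\beta]=0,\qquad \partial\beta+[\bar\varphi\wedge\chi]=0 .
\]
Hence $\cH$ is the orthogonal sum of the spaces $\cH_k$ of solutions with $\beta$ in $\bh_k$ and $\chi$ in $\bfm_{k+1}$. These are the harmonic forms for the Dolbeault resolution of \eqref{Ck}, so $\cH_k\cong\mathbb H^1(C_k)$.

The abelian algebra $\ft^-$ commutes with $\zeta$ and acts on each $\cH_k$ by skew operators commuting with $I$. So there is a further orthogonal splitting into spaces $\cH_{k,\lambda}$, indexed by real linear forms $\lambda$ on $\ft^-$, on which $[\xi,v]=-\lambda(\xi)Iv$. For $v\in\cH_k$ we have $[\zeta,v]=-kI\alpha-(k+1)Ib$. The identity $\mu_\xi(v)=\langle[\xi,v],Iv\rangle$ now gives
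\begin{equation}\label{diag}
Q_\zeta(v)=-\sum k\,\|v_{k,\lambda}\|^2,\qquad
\mu_\xi(v)=-\sum\lambda(\xi)\,\|v_{k,\lambda}\|^2\quad(\xi\in\ft^-).
\end{equation}

The involution $\sigma$ anticommutes with $I$, with $\ad\zeta$ and with $\ad\ft^-$. It therefore acts on each $\cH_{k,\lambda}$ as a conjugate-linear involution. In particular, every nonzero $\cH_{k,\lambda}$ contains a $\sigma$-invariant unit vector.

\begin{prop}\label{farkas}
There is a multiplier for which $\cH_k=0$ for all $k>0$.
\end{prop}

\begin{proof}
Start with any multiplier $\zeta$, and call $(k,\lambda)$ a weight if $\cH_{k,\lambda}\neq0$. Replacing $\zeta$ by $\zeta+\xi$ changes $k$ to $k+\lambda(\xi)$. So we need $\xi\in\ft^-$ with $k+\lambda(\xi)\le0$ for all weights. Suppose there is none. By Farkas' lemma there are distinct weights $(k_i,\lambda_i)$ and numbers $r_i>0$ with
\begin{equation}\label{comb}
\sum r_i\lambda_i=0,\qquad \sum r_ik_i>0 .
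\end{equation}
Choose such a family with as few members as possible. Then no indices $i,j$, equal or not, satisfy
\begin{equation}\label{pair}
k_i+k_j+1=0,\qquad \lambda_i+\lambda_j=0 .
\end{equation}
Otherwise we could subtract $\min(r_i,r_j)$ from $r_i$ and $r_j$, or delete the term if $i=j$. This preserves \eqref{comb} and shortens the family.

Choose $\sigma$-invariant vectors $v_i=(\beta_i,\chi_i)\in\cH_{k_i,\lambda_i}$ with $\|v_i\|^2=r_i$, and let $v=\sum v_i$. By \eqref{diag}, $Q_\zeta(v)<0$ and $\mu_\xi(v)=0$ for $\xi\in\ft^-$. If instead $\xi\in\fz^-$ is $\bfm$-valued, then
\[
\mu_\xi(v)=4\operatorname{Re}\sum_{i,j}\int B(\xi,[\beta_i\wedge\chi_j]).
\]
Since $\xi$ commutes with $\zeta$ and $\ft^-$, the $(i,j)$ term vanishes unless \eqref{pair} holds. Thus $\mu_\xi(v)=0$ for all $\xi\in\fz^-$.

Lemma~\ref{kur} now gives a path of flat connections on $N$. By \eqref{Q} their energy is $\|\psi\|^2+t^2Q_\zeta(v)+O(t^3)$, contradicting minimality.
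\end{proof}

\begin{rem}
Convexity conditions on the weights of the center of a centralizer were used by Kim and Pansu \cite{kp} to decide when a representation can be deformed to a Zariski dense one. Proposition~\ref{farkas} uses a condition of the same kind, with the energy as an extra coordinate.
\end{rem}

The next step follows the Riemann--Roch argument that Bradlow, Garc\'ia-Prada and Gothen \cite{bgg} use at smooth points.

\begin{cor}\label{iso}
For this multiplier and every $k>0$, the map \eqref{Ck} is an isomorphism at every point of $X$.
\end{cor}

\begin{proof}
Since the metric is harmonic, the Higgs bundle $(\bg\otimes\cx,\ad\varphi)$ is semistable of degree zero \cite{h1,si}. So a nonzero holomorphic subbundle $F$ killed by $\ad\varphi$ has $\deg F\le0$, and
\begin{equation}\label{RR}
h^1(F)\ \ge\ (\ell-2)\operatorname{rank}F-\deg F\ >\ 0 .
\end{equation}
Let $\mathcal K$ and $\mathcal Q$ be the kernel and cokernel sheaves of \eqref{Ck}. In the exact sequence
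\[
0\to H^1(\mathcal K)\to\mathbb H^1(C_k)\to H^0(\mathcal Q)\to0
\]
the middle term vanishes. Hence $\mathcal K=0$ by \eqref{RR}. The sheaf $\mathcal Q$ has no sections, so it has no torsion and is a vector bundle. The Killing form identifies $\mathcal Q^*\otimes K$ with the kernel of $\ad\varphi$ on $\bfm_{-k-1}$. By Serre duality this kernel has $h^1=0$, so it vanishes by \eqref{RR}.
\end{proof}

\section{Graded Symmetric Pairs}\label{sec4}

In this section only, all Lie algebras and groups are complex. Let $\fg=\fh\oplus\fm$ be a semisimple Lie algebra with an involution $\theta$ and no $\theta$-stable ideals other than $0$ and $\fg$. Let $H$ be the connected subgroup of the adjoint group with Lie algebra $\fh$. Let $s\in\fh$ be semisimple with real eigenvalues, with eigenspaces $\fh_k$ and $\fm_k$, and let $H_0$ be its centralizer in $H$. Put
\[
U=\{u\in\fm_1\ |\ \ad u:\fh_k\to\fm_{k+1}\text{ is bijective for all }k>0\}.
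\]
We assume that
\begin{equation}\label{hyp}
s\ne0,\qquad s\text{ is $B$-orthogonal to the center of }\fh,\qquad U\ne\emptyset .
\end{equation}

A \emph{triple} will mean nonzero elements $x\in\fh$ and $e,f\in\fm$ with $[x,e]=e$, $[x,f]=-f$ and $[e,f]=2x$. It splits $\fg$ into irreducible modules, which we call \emph{strings}. A string of \emph{spin} $j$ has $x$-weights $j,j-1,\dots,-j$. Its \emph{top} is killed by $\ad e$ and its \emph{bottom} by $\ad f$.

\begin{defn}[\cite{bcggo}]
A triple in a simple Lie algebra is \emph{magical} for $\theta$ if all strings of spin $0$ lie in $\fh$ and all tops of positive spin lie in $\fm$.
\end{defn}

\begin{prop}\label{lie}
Assume \eqref{hyp}. Then $\fg$ is simple, and there is a magical triple with $e\in U$, $x\in\fh_0$ and $f\in\fm_{-1}$. The stabilizer $S$ of $e$ in $H_0$ centralizes the triple. With $V=\fm_1\cap\ker\ad f$, the action map
\begin{equation}\label{slice}
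H_0\times^S(e+V)\longrightarrow U
\end{equation}
is an isomorphism.
\end{prop}

\begin{proof}
\emph{Step 1: the choice of $e$.} The elements of $\fm_1$ are nilpotent, and $H$ has finitely many nilpotent orbits in $\fm$ \cite{kr}. For $u\in\fm_1$ we have $[\fh,u]\cap\fm_1=[\fh_0,u]$, so $H_0u$ is open in $Hu\cap\fm_1$. Thus $H_0$ has finitely many orbits in $\fm_1$, as in \cite{vi}.

The set $U$ is the complement of the zeros of a determinant, so it is affine. It has a dense orbit, so its invariant functions are constant, and it has a unique closed orbit $H_0e$. By Matsushima's theorem the stabilizer $S$ is reductive. If $e=0$, then $\fh_k=0$ for all $k\neq0$ and $s$ is central in $\fh$. Since $B(s,s)>0$, this contradicts \eqref{hyp}. So $e\neq0$, and the graded Jacobson--Morozov theorem gives a triple with $x\in\fh_0$ and $f\in\fm_{-1}$.

The space $\operatorname{Lie}(S)\cap[e,\fg]$ is an ideal of $\operatorname{Lie}(S)$. Its elements are sums of tops of positive spin, so they are nilpotent. Since $S$ is reductive,
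\begin{equation}\label{red}
\operatorname{Lie}(S)\cap[e,\fg]=0 .
\end{equation}
For $g\in S$ the element $gx-x$ lies in this space. Hence $S$ fixes $x$, and therefore $f$.

The element $z=s-x$ centralizes the triple, has real eigenvalues, and is central in $\operatorname{Lie}(S)$. Let $\ft\ni z$ be the Lie algebra of a maximal torus of $S$. Choose the strings so that their tops are eigenvectors of $\theta$ and $\ft$. Then $z$ acts on each string by a real scalar $c$, its \emph{charge}.

\smallskip
\emph{Step 2: bounds on the charges.} By the definition of $U$, a string with top in $\fh$ has $j+c\le0$. By \eqref{red} the inequality is strict if $j>0$. A string with bottom in $\fm$ has $c-j\le1$.

The Killing form pairs the top of a string with the bottom of a string of the same spin and opposite charge, in the same eigenspace of $\theta$. The top and bottom of a string lie in the same eigenspace exactly when $j\in\Z$. Applying the inequalities to a string and its dual leaves four possibilities:
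\begin{equation}\label{table}
\begin{array}{l|ll}
 &\text{top in }\fh\qquad&\text{top in }\fm\\ \hline
j\in\Z& j=c=0& |c|\le j+1\\
j\notin\Z& c<-j& c>j
\end{array}
\end{equation}
Let $\fg^0$ be the sum of the strings with $j\in\Z$. Let $\fg^+$ and $\fg^-$ be the sums of the other strings with tops in $\fm$ and in $\fh$ respectively.

\smallskip
\emph{Step 3: $\fg^-\oplus\fg^0\oplus\fg^+$ is a grading.} Take two strings in $\fg^+$, with spins $j$ and $j'$. A string occurring in their bracket has integer spin $k\le j+j'$ and charge greater than $j+j'$. By \eqref{table}, $k+1>j+j'$, so $k=j+j'$. Its top is then the bracket of the two tops, which lies in $\fh$. This contradicts \eqref{table}. So $\fg^+$ is abelian, and the same argument applies to $\fg^-$.

The spaces $\fg^\pm$ are isotropic and dual to each other, and $[\fg^0,\fg^\pm]\subset\fg^+\oplus\fg^-$. Since $B([\fg^0,\fg^\pm],\fg^\pm)=0$, it follows that $[\fg^0,\fg^\pm]\subset\fg^\pm$. Thus there is an element $z_0\in\fh$, centralizing the triple, that acts by $\pm1$ on $\fg^\pm$ and by $0$ on $\fg^0$.

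\smallskip
\emph{Step 4: every string in $\fg^\pm$ has spin $\frac12$.} Let $W\subset\fg^+$ be a string of spin $j$ on which $\ft$ acts by $\lambda$. Then $\lambda\ne0$, because the charge is positive. Let $\iota$ be an $\mathfrak{sl}_2$-isomorphism from $W$ onto a dual string in $\fg^-$. The form $\omega(u,v)=B(u,\iota v)$ on $W$ is invariant and nonzero, so it is symplectic.

Consider the equivariant map $u\wedge v\mapsto[u,\iota v]-[v,\iota u]$. The summands of $\Lambda^2W$ have spin $2j-r$ with $r$ odd. The top of $W$ is in $\fm$, the top of $\iota W$ is in $\fh$, and $\ad f$ exchanges $\fh$ and $\fm$. So the top of each summand is mapped into $\fh$. By \eqref{table} only spin $0$ survives, and
\begin{equation}\label{y}
[u,\iota v]-[v,\iota u]=\omega(u,v)\,y
\end{equation}
for some $y\in\fh$ that commutes with the triple and with $\ft$. Hence $y\in\ft$. Pairing \eqref{y} with $\ft$ shows that $y$ is $B$-dual to $2\lambda$. The Killing form is positive definite on the real span of the cocharacters of a torus, so $\lambda(y)>0$.

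Since $\fg^+$ is abelian, $[[u,\iota v],w]$ is symmetric in $u,w\in W$. Bracket \eqref{y} with $w$ and sum cyclically. The left side cancels, leaving
\[
\omega(u,v)\,w+\omega(v,w)\,u+\omega(w,u)\,v=0\qquad\text{for all }u,v,w\in W.
\]
This forces $\dim W=2$. The claim for $\fg^-$ follows by duality.

\smallskip
\emph{Step 5: $\fg^\pm=0$.} Suppose not. The kernel of the action of $\fg^0$ on $\fg^+$ also kills $\fg^-$, so it is a proper $\theta$-stable ideal of $\fg$. The action is therefore faithful.

Put $J=x+\frac12z_0$. By Step~4, $\ad J$ kills $\fh\cap\fg^\pm$ and equals $\frac12(1-\theta)$ on $\fg^+$. On $\fg^+$ it thus commutes with the action of $\fh\cap\fg^0$, and faithfulness gives $[J,\fh\cap\fg^0]=0$. So $J$ is central in $\fh$. But $z$ and $z_0$ are orthogonal to $x$, and $z$ is positive on $\fg^+$ and negative on $\fg^-$. Therefore
\[
B(s,J)=B(x,x)+\tfrac12B(z,z_0)>0,
\]
contradicting \eqref{hyp}.

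\smallskip
\emph{Step 6: the triple is magical.} By \eqref{table}, all tops of positive spin now lie in $\fm$. Let $v\in\fm$ centralize the triple. Bracketing with $v$ sends such a top into $\fh$ and preserves its spin, so the result is zero. Thus $v$ commutes with all strings of positive spin. The subalgebra they generate is normalized by the strings of spin $0$, so it is a nonzero $\theta$-stable ideal and equals $\fg$. Hence $v=0$.

If $\fg$ were not simple, it would be a sum of two ideals exchanged by $\theta$. Writing $e=e_1+e_2$ accordingly, $e_1-e_2$ would be a top of spin $1$ in $\fh$. So $\fg$ is simple.

\smallskip
\emph{Step 7: the slice.} We have $\fm_1=[\fh_0,e]\oplus V$. The space $V$ is spanned by bottoms with $c=j+1>0$, so $\exp(-tz)\in S$ contracts $e+V$ to $e$. In particular $e+V\subset U$.

Both sides of \eqref{slice} are smooth affine $H_0$-varieties whose quotient is a point. The map is \'etale at $[1,e]$ and carries the closed orbit isomorphically onto the closed orbit. Luna's fundamental lemma \cite{lu} says that, on a saturated neighborhood of that orbit, such a map is the pullback of an \'etale map between the quotients. As both quotients are points, \eqref{slice} is an isomorphism.
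\end{proof}

\section{The Components}\label{sec5}

We return to real groups. The compact case is handled by the method of Ho and Liu \cite{hl1,hl2}. With the presentation \eqref{pres} it applies to every $\ell\ge3$.

\begin{lemma}\label{compact}
If $H$ is compact and connected, every fiber of $o:\Hom(\Gamma,H)\to\pi_1H/2\pi_1H$ is nonempty and connected.
\end{lemma}

\begin{proof}
The universal cover of $H$ is $H_1\times\R^r$, with $H_1$ compact and simply connected. The fiber over the class of $\kappa\in\pi_1H$ is the image of the set of solutions of $[a,b]c_1^2\cdots c_{\ell-2}^2=\kappa$ in this cover. That set is the product of a nonempty affine space and a compact set $Y\subset H_1^\ell$.

The commutator map of $H_1$ is surjective by Got\^o's theorem, and it has connected fibers by \cite[Theorem~7.2]{amm}. So the projection $Y\to H_1^{\ell-2}$ to the variables $c_i$ is onto and has connected fibers. Hence $Y$ is nonempty and connected.
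\end{proof}

Next we recall the Cayley components. Let $\fg$ be a real form of a complex simple Lie algebra, and let $\widehat G$ be the group of real points of the adjoint group. Suppose that $(e,x,f)$ is magical for the Cartan involution. Let $C$ be the centralizer of the triple in the complexified maximal compact subgroup. Say that a $\widehat G$-Higgs bundle on $X$ is in \emph{Slodowy form} if
\begin{itemize}
\item its principal bundle is induced, through $(c,t)\mapsto c\,t^{-x}$, from a holomorphic $C$-bundle $E_C$ and the frame bundle $K^\times$ of $K$, and
\item its Higgs field is $e+\varphi'$, where $\varphi'$ takes values in $\fm_\cx\cap\ker\ad f$.
\end{itemize}
The roles of $e$ and $f$ are interchanged in \cite{bcggo}.

\begin{theorem}[\cite{bcggo,glw}]\label{cayley}
\begin{enumerate}
\item[(a)] The polystable Higgs bundles in Slodowy form make up a union of connected components of the moduli space, called the Cayley components.
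\item[(b)] The corresponding representations of $\Gamma^+$ are $\Theta$-positive. In particular they are Anosov, discrete and faithful.
\item[(c)] The algebra $\fg$ is Hermitian of tube type or belongs to the list \eqref{list}. In the Hermitian case these representations have maximal, hence nonzero, Toledo invariant.
\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem~B]{bcggo}. That theorem parametrizes the components by polystable pairs $(E_C,\varphi')$, which gives the same set. Indeed, a destabilizing reduction of the pair also destabilizes the Higgs bundle, since $\operatorname{Lie}(C)$ kills $e$ and is orthogonal to $x$. A semistable pair may then be replaced by its polystable limit without changing the point of the moduli space.

Part (b) combines \cite[Theorems~A and~E]{bcggo} with \cite{glw}; see the end of the introduction of \cite{bcggo}. Part (c) is the classification in \cite[Theorems~C and~D]{bcggo}. For a Hermitian form it leaves only the maximal components \cite{bgr} and the Hitchin components of $\mathfrak{sp}(2n,\R)$, which are maximal by \cite{bilw}.

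\begin{defn}
A component of $\Hom(\Gamma,G)$ is \emph{standard} if it contains a representation into a compact subgroup. It is \emph{positive} if, for some simple ideal of $\fg$, the induced representations of $\Gamma^+$ in the adjoint group of that ideal lie in a Cayley component.
\end{defn}

By Theorem~\ref{cayley}(a), positivity can be tested on a single representation.

\begin{theorem}\label{main}
Let $\Gamma$ be the fundamental group of a closed non-orientable surface of negative Euler characteristic, and let $G$ be a connected real semisimple Lie group with finite center.
\begin{enumerate}
\item Every component of $\Hom(\Gamma,G)$ is either standard or positive, and not both.
\item The map $o$ is a bijection from the set of standard components to $\pi_1G/2\pi_1G$.
\item A positive component consists of discrete faithful representations, and the ideal in its definition belongs to the list \eqref{list}.
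\end{enumerate}
\end{theorem}

\begin{proof}
Every compact subgroup is conjugate into $H$, the group $G$ is connected, and $\pi_1H=\pi_1G$. So (2) follows from Lemma~\ref{compact}.

For (3), let $\rho$ lie in a positive component. By Theorem~\ref{cayley}(b), a projection of $\rho|_{\Gamma^+}$ is discrete and faithful, and hence so is $\rho|_{\Gamma^+}$. As $\Gamma^+$ has index two and $\Gamma$ is torsion-free, the same holds for $\rho$. If the ideal were Hermitian, the connected group $G$ would preserve the K\"ahler form of its symmetric space. The pullback of that form to $X$ by a $\Gamma$-equivariant map would be $\sigma$-invariant, so its integral would vanish. This contradicts Theorem~\ref{cayley}(c), and (3) follows.

A representation into a compact group is not discrete and faithful, so no component is both standard and positive.

Now let $\cC$ be any component. Take the minimizer of Lemma~\ref{min} and the multiplier $\zeta$ of Proposition~\ref{farkas}. If $\psi=0$, the holonomy is conjugate into $H$ and $\cC$ is standard. Otherwise, project to a simple ideal of $\fg$ in which $\psi$ is nonzero. The complexification of this ideal has no proper nonzero $\theta$-stable ideal. Let $s$ be the value of $i\zeta$ at a point. It is nonzero by \eqref{mult}, and the other two conditions in \eqref{hyp} hold by Lemma~\ref{multlemma} and Corollary~\ref{iso}. So Proposition~\ref{lie} applies.

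The parallel section $\zeta$ reduces the principal bundle of the Higgs bundle to a holomorphic $H_0$-bundle $E_0$. By Corollary~\ref{iso}, the Higgs field defines a holomorphic map $E_0\times_XK^\times\to U$. It is equivariant for $H_0\times\cx^*$: the change of frame by $(g,t)$ sends a value $u$ to $t^{-1}g^{-1}u$.

The elements $(c\,t^{-x},t)$ with $c\in S$ preserve $e+V$. By \eqref{slice}, the frames in which $\varphi$ takes its value in $e+V$ form a holomorphic reduction to the group of these elements, which is $S\times\cx^*$. Since $S\subset C$, the Higgs bundle is in Slodowy form. It is polystable because it carries a harmonic metric. By Theorem~\ref{cayley}(a), $\cC$ is positive.
\end{proof}

\begin{cor}
A component of $\Hom(\Gamma,G)$ consists entirely of discrete faithful representations if and only if it is positive. Every representation that is not discrete and faithful lies in the component of a representation into a compact subgroup.
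\end{cor}

\begin{cor}\label{count}
If no simple ideal of $\fg$ belongs to the list \eqref{list}, then $o$ induces a bijection
\[
\pi_0\Hom(\Gamma,G)\ \cong\ \pi_1G/2\pi_1G .
\]
\end{cor}

\begin{rem}
The connectedness of $G$ cannot be dropped. For $PGL(2,\R)$ there is an integer-valued twisted Euler class, which produces further components \cite{p2}.
\end{rem}

\section{Examples}\label{sec6}

In all of the following, the number of components is independent of $\ell\ge3$.

\medskip
\noindent{\bf Example 1: \it Hermitian groups.}
Corollary~\ref{count} applies to every group of Hermitian type. The groups $Sp(2n,\R)$, $SU(p,q)$ with $p,q\ge1$, and $SO^*(2n)$ with $n\ge2$ have fundamental group $\Z$. For each of them $\Hom(\Gamma,G)$ has exactly two components. For $SO_0(2,n)$ with $n\ge3$ it has four. The case $G=PSL(2,\R)$ is Palesi's theorem \cite{p1}.

\medskip
\noindent{\bf Example 2: \it Other groups without positive components.}
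The corollary also covers all complex groups and all groups of real rank one. Thus there are two components for $SO_0(1,n)$ with $n\ge 3$. The representation space is connected for the simply connected groups $Sp(p,q)$ and $SL(n,\mathbb H)$.

\medskip
\noindent{\bf Example 3: \it Split groups.}
Let $\widehat G$ be the real points of the split adjoint group of type $A_n$ ($n\ge2$), $D_n$ ($n\ge4$), $E_6$, $E_7$, $E_8$ or $G_2$. Let $G$ be its identity component, and let $\iota:PGL(2,\R)\to\widehat G$ be the principal homomorphism.

\begin{prop}\label{split}
The number of positive components of $\Hom(\Gamma,G)$ is $|\pi_0\widehat G|$ if $\iota(\operatorname{diag}(1,-1))\in G$, and is zero otherwise.
\end{prop}

\begin{proof}
For these real forms every magical triple is principal \cite{bcggo}, so the Cayley components are the Hitchin components. Let $\rho$ be the minimizer in a positive component. Its Higgs field lies in $\bfm_1\otimes K$, so it is nilpotent. The only such point of the Hitchin section is the uniformizing one \cite{h2}.

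Hence, up to conjugation in $\widehat G$, the representation $\rho$ agrees on $\Gamma^+$ with $\iota\circ\rho_0$, where $\rho_0:\Gamma\to PGL(2,\R)$ is the holonomy of the hyperbolic metric. The centralizer of $\iota\rho_0(\Gamma^+)$ is trivial, so they agree on $\Gamma$. The image lies in $G$ exactly when $\iota(\operatorname{diag}(1,-1))\in G$.

In that case the $\widehat G$-conjugates of $\iota\circ\rho_0$ form $|\pi_0\widehat G|$ orbits under $G$. The Hitchin representations of $\Gamma^+$ form a principal $\widehat G$-bundle over a ball \cite{h2}, so these orbits lie in different components.
\end{proof}

For $G=PSL(n,\R)$ we have $\widehat G=PGL(n,\R)$, which is connected for odd $n$ and has two components for even $n$. For even $n$, the element $\iota(\operatorname{diag}(1,-1))$ is represented by a matrix of determinant $(-1)^{n/2}$. For $n\ge3$, the group $\pi_1G$ is $\Z/2$, $\Z/4$ or $(\Z/2)^2$ according as $n$ is odd, $n\equiv2$ or $n\equiv0$ modulo $4$.

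In types $G_2$, $E_6$ and $E_8$, the group $\widehat G$ is connected and $\pi_1G=\Z/2$. In type $E_7$, $\pi_1G=\Z/4$, and $\pi_0\widehat G=\Z/2$ is the coweight lattice modulo the coroot lattice. The class of $\iota(\operatorname{diag}(1,-1))$ is that of the half-sum of the positive coroots, which is nonzero. Theorem~\ref{main} and Proposition~\ref{split} give the following counts.

\medskip
\begin{center}
\begin{tabular}{lccc}
$G$ & standard & positive & total\\[1mm]
$PSL(n,\R)$, $n\ge3$ odd & 2 & 1 & 3\\
$PSL(n,\R)$, $n\equiv2 \bmod 4$ & 2 & 0 & 2\\
$PSL(n,\R)$, $n\equiv0 \bmod 4$ & 4 & 2 & 6\\
$G_{2(2)}$, $E_{6(6)}$, $E_{8(8)}$ & 2 & 1 & 3\\
$E_{7(7)}$ & 2 & 0 & 2
\end{tabular}
\end{center}
\medskip

For $\mathfrak{so}(p,q)$ with $3\le p<q$, for $\mathfrak f_{4(4)}$, and for the last three algebras in \eqref{list}, Theorem~\ref{main} counts the standard components and shows that all others are positive. We have not enumerated the positive components in those cases.

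\end{document}
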